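\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\re}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator*{\slim}{s-lim}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\title[Dispersive estimates for long-range potentials]{Sharp Dispersive Estimates at Positive Energies\\ for Long-range Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the optimal $L^1$--$L^\infty$ decay rate, away from zero energy, for Schr\"odinger operators on $\re^d$, $d\geq2$, with potentials of order $-\mu$, $0<\mu\leq1$, is $|t|^{-1/2-(d-1)\mu/(1+\mu)}$. In particular, Coulomb decay is enough for the free rate. If $d\geq3$, the free rate fails for every potential in these classes which decays more slowly by a power.
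\end{abstract}

\maketitle

\section{Introduction}

We study the propagator of the Schr\"odinger operator
\[
H=H_0+V,\qquad H_0=-\tfrac12\triangle,
\]
on $L^2(\re^d)$, $d\geq2$. The potential is of long-range type:

\begin{ass}\label{ass-V}
$V\in C^\infty(\re^d;\re)$, and there is $\mu\in(0,1]$ such that
\[
|\pa_x^\alpha V(x)|\leq C_\alpha\jap{x}^{-\mu-|\alpha|},\quad x\in\re^d,
\]
for every multi-index $\alpha$.
\end{ass}

Then $H$ is self-adjoint on $H^2(\re^d)$, and its spectrum in $(0,\infty)$ is purely absolutely continuous. We write $\|\cdot\|_{p\to q}$ for the operator norm from $L^p$ to $L^q$. The free propagator obeys the dispersive estimate $\|e^{-itH_0}\|_{1\to\infty}\leq C|t|^{-d/2}$, and we ask what remains of this estimate for $H$. Bound states and threshold resonances destroy it even for $V\in C_0^\infty(\re^d)$, so we remove them by an energy cut-off. High energies are not removed.

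\begin{ass}\label{ass-chi}
$\chi\in C^\infty(\re;\re)$ is supported in $(0,\infty)$, is constant near $+\infty$, and does not vanish identically.
\end{ass}

We set
\[
\sigma=\frac{d-1}{2}\cdot\frac{1-\mu}{1+\mu}.
\]

\begin{thm}\label{thm-upper}
Under Assumptions~\ref{ass-V} and \ref{ass-chi}, the integral kernel of $e^{-itH}\chi(H)$ satisfies
\[
|K(t,x,y)|\leq C|t|^{-d/2}\bigl(1+\min(|t|,|x|,|y|)\bigr)^{\sigma},\quad t\neq0,\ x,y\in\re^d.
\]
In particular, $\|e^{-itH}\chi(H)\|_{1\to\infty}\leq C|t|^{-d/2}\jap{t}^{\sigma}$, and there is no loss if $\mu=1$.
\end{thm}

The exponent cannot be improved for any $d$ and $\mu$.

\begin{thm}\label{thm-lens}
Let $0<\mu<1$ and $E>0$. There is a potential satisfying Assumption~\ref{ass-V} such that
\[
\limsup_{t\to\infty}\,t^{d/2-\sigma}\,\|e^{-itH}\chi(H)\|_{1\to\infty}>0
\]
for every $\chi$ as in Assumption~\ref{ass-chi} with $\chi(E)\neq0$.
\end{thm}

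That potential is specially designed, but in dimensions $d\geq3$ some loss occurs for all slowly decaying potentials. Let
\[
\mu_*=\sup\{\nu\mid V(x)=O(|x|^{-\nu})\text{ as }|x|\to\infty\}\in[\mu,\infty]
\]
be the exact decay exponent of $V$. By interpolation on dyadic annuli, the bounds in Assumption~\ref{ass-V} hold with $\mu$ replaced by any $\nu<\mu_*$.

\begin{thm}\label{thm-all}
Let $d\geq3$, and suppose Assumptions~\ref{ass-V}, \ref{ass-chi} and $\mu_*<1$. If $2<q\leq\infty$, $1/q+1/q'=1$ and $\sigma_0<\frac{1-\mu_*}{6(1+\mu_*)}$, then
\[
\limsup_{t\to\infty}\,t^{(d/2-\sigma_0)(1-2/q)}\,\|e^{-itH}\chi(H)\|_{q'\to q}=\infty.
\]
\end{thm}

Theorems~\ref{thm-upper} and \ref{thm-all} together give a characterization.

\begin{cor}
Let $d\geq3$, and suppose Assumptions~\ref{ass-V} and \ref{ass-chi}. Then $\|e^{-itH}\chi(H)\|_{1\to\infty}=O(t^{-d/2+\e})$ as $t\to\infty$ for all $\e>0$ if and only if $V(x)=O(|x|^{-1+\e})$ for all $\e>0$.
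\end{cor}

\begin{rem}
The value of $\sigma$ has an optical explanation. A ray passing the origin at distance $R$ is deflected by an angle $O(R^{-\mu})$. Hence rays issued at distance $\rho$ from the origin can be focused only if $R\lesssim\rho^{1/(1+\mu)}$. In free space the rays which interfere constructively fill a disc of radius $\rho^{1/2}$. The ratio of the volumes of these two $(d-1)$-dimensional discs is $\rho^\sigma$.
\end{rem}

\begin{rem}
If $W$ is any complete modified wave operator, then
\[
e^{-itH}\chi(H)^2=W\chi(H_0)\,e^{-itH_0}\,(W\chi(H_0))^*.
\]
Thus, under the hypotheses of Theorem~\ref{thm-all}, $W\chi(H_0)$ is unbounded on $L^q$ for all $q>2$, whichever modifier is used. On the line, the unboundedness of modified wave operators was proved by Hoshiya--Taira \cite{HT2}.
\end{rem}

\begin{rem}
We make no claim about a neighborhood of zero energy. The behavior there depends on the sign of $V$ and on threshold resonances, and is not determined by $\mu$.
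\end{rem}

Dispersive estimates are well understood for potentials of fast decay; see Journ\'e--Soffer--Sogge \cite{JSS}, Yajima \cite{Yaj}, Beceanu--Goldberg \cite{BG} and the survey \cite{Sch}. These works treat $V$ as a perturbation of the free resolvent or propagator, and need decay faster than $|x|^{-2}$, at least in an averaged sense. The known pointwise estimates for long-range potentials concern one dimension or the exact Coulomb potential. Black--Toprak--Vergara--Zou \cite{BTVZ} obtained the rate $t^{-3/2}$ for radial data and the repulsive Coulomb potential in $\re^3$. Hoshiya--Taira \cite{HT1} treated negative Coulomb-like potentials on the line, and Gao--Jia--Zhang \cite{GJZ} proved sharp estimates for the attractive Coulomb potential.

For more general long-range perturbations, the free rate is known between two out-going, or two in-coming, cut-offs. This is the basis of the Strichartz estimates of Bouclet--Tzvetkov \cite{BT1,BT2} and Mizutani \cite{Miz}. (Without an energy cut-off, Strichartz estimates can fail \cite{GVV}.) The transition from in-coming to out-going states is not needed there, and to our knowledge its decay rate was not known. It is the source of the loss in our theorems. A loss caused by focusing was found on conic manifolds by Jia--Zhang \cite{JZ}, where each multiplicity of a conjugate point costs a factor $|t|^{1/2}$. In our setting the focusing becomes weaker at infinity, and the exponent varies continuously with $\mu$.

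Our starting point is the idea of Nakamura \cite{N} that, for every $\mu>0$, the scattering operator is a Fourier integral operator whose phase generates the classical scattering map. This phase is the difference of the two Isozaki--Kitada phases \cite{IK1,IK2}, and the amplitude is the derivative of a cut-off along the trajectories, so that its integral along each trajectory is bounded. The case $\mu>1/2$ goes back to Yafaev \cite{Y1}. We place this oscillatory integral between two point sources. Its critical points can be arbitrarily degenerate, so instead of applying the stationary phase method we estimate the volume of the set of almost critical points. For the lower bounds we use a WKB construction and the Gaussian wave packets of Hagedorn \cite{Hag}.

Section~\ref{sec-cl} contains the classical mechanics: the phase functions, the volume estimate, and the existence of conjugate points. In Section~\ref{sec-mod} we recall the modifiers and express a point source in terms of wave operators. Theorem~\ref{thm-upper} is proved in Section~\ref{sec-upper}, and Theorems~\ref{thm-lens} and \ref{thm-all} in Section~\ref{sec-lower}. An integration by parts lemma is given in Appendix~\ref{app}.

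\section{Classical mechanics}\label{sec-cl}

\subsection{Phase functions}\label{sub-phase}

The following conventions are in force throughout the proof of Theorem~\ref{thm-upper}. We fix compact intervals $I_0,I_1,I_2\subset(0,\infty)$, each contained in the interior of the next, and set $\Omega_j=\{\xi\mid|\xi|^2/2\in I_j\}$. We write $\Omega_2=\{k_0\leq|\xi|\leq k_1\}$. High energies will be handled by scaling, so we keep track of the size of $V$:
\begin{equation}\label{eq-delta}
|\pa_x^\alpha V(x)|\leq C_\alpha\,\delta\,\jap{x}^{-\mu-|\alpha|},\qquad0<\delta\leq1.
\end{equation}
We treat two cases at the same time.
\begin{itemize}
\item[(I)] $V$ is fixed and $\delta=1$.
\item[(II)] The $C_\alpha$ are fixed, and $V$ is any potential satisfying \eqref{eq-delta} with $\delta\leq\delta_0$. Here $\delta_0$ is so small that $|2V+x\cdot\pa_xV|\leq\min I_2$.
\end{itemize}
In case (II) all constants and symbol estimates are uniform in $V$ and $\delta$.

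We fix a small $\e>0$, depending only on $d,k_0,k_1$. The constant implied in a term written $O(\e X)$ also depends only on $d,k_0,k_1$. Other constants may depend on $\e$. We write $X\approx Y$ if $Y/C_0\leq X\leq C_0Y$, where $C_0=4(k_1+1/k_0)$.

Let $S^m$ be the class of symbols with $|\pa_x^\alpha\pa_\xi^\beta a(x,\xi)|\leq C_{\alpha\beta}\jap{x}^{m-|\alpha|}$, and let
\[
\Gamma_\pm(\theta)=\{(x,\xi)\mid\angle(x,\pm\xi)\leq\theta\},\qquad0<\theta<\pi.
\]
Symbol estimates on $\Gamma_\pm(\theta)$ are meant locally uniformly in $\xi\neq0$. We fix $\zeta\in C^\infty(\re^d)$ with $\zeta(x)=0$ for $|x|\leq1$ and $\zeta(x)=1$ for $|x|\geq2$.

We solve the eikonal equation approximately by iteration, as in \cite{Y2}. Set
\[
Q_\pm F(x,\xi)=\int_0^{\pm\infty}\bigl(F(x+s\xi,\xi)-F(s\xi,\xi)\bigr)ds,
\]
so that $\xi\cdot\pa_xQ_\pm F=-F$. If $(x,\xi)\in\Gamma_\pm(\theta)$ and $\pm s\geq0$, then $(x+s\xi,\xi)\in\Gamma_\pm(\theta)$ and $|x+s\xi|\geq c(|x|+|s|)$. Hence $F\in S^{-\nu}$ on $\Gamma_\pm(\theta)$, $\nu>0$, implies $\pa_xQ_\pm F\in S^{-\nu}$ there. Let $n_0=\lfloor1/\mu\rfloor$ and
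\[
u_{\pm,1}=Q_\pm V,\qquad u_{\pm,n}=\frac12\sum_{j+l=n}Q_\pm(\pa_xu_{\pm,j}\cdot\pa_xu_{\pm,l}),\qquad\tilde u_\pm=\sum_{n=1}^{n_0}u_{\pm,n}.
\]
With $\mu_0=(n_0+1)\mu-1\in(0,\mu]$, we have on every $\Gamma_\pm(\theta)$
\begin{equation}\label{eq-eik}
\delta^{-1}\pa_x\tilde u_\pm\in S^{-\mu},\qquad V_\pm:=\xi\cdot\pa_x\tilde u_\pm+\tfrac12|\pa_x\tilde u_\pm|^2+V\in S^{-1-\mu_0}.
\end{equation}

\begin{lem}\label{lem-phase}
There are $R_0\geq2$ and real symbols $u_\pm\in S^{1-\mu/2}$ on $\re^{2d}$ such that
\begin{equation}\label{eq-small}
u_\pm(0,\xi)=0,\qquad|\pa_x\pa_\xi^ju_\pm|\leq\e\quad(j=0,1,2),
\end{equation}
and $u_\pm=\tilde u_\pm$ on $\Gamma^0_\pm=\Gamma_\pm(\pi-\e/8)\cap\{|x|\geq R_0,\ \xi\in\Omega_2\}$.
\end{lem}

\begin{proof}
Since $\tilde u_\pm(0,\xi)=0$, radial integration gives $\tilde u_\pm\in S^{1-\mu/2}$ on every $\Gamma_\pm(\theta)$. We multiply $\tilde u_\pm$ by cut-offs in $\angle(x,\pm\xi)$ and in $\xi$, and then by $\zeta(2x/R_0)$. The derivatives in \eqref{eq-small} are bounded by $CR_0^{-\mu/2}$ with $C$ independent of $R_0$, and we take $R_0$ large.
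\end{proof}

Our phase functions are $\f_\pm(x,\xi)=x\cdot\xi+u_\pm(x,\xi)$.

\subsection{Rays joining two distant points}\label{sub-volume}

Let $t\geq0$ and $x,y\in\re^d$, and suppose $r=|x|\geq\rho=|y|\geq1$. For $k>0$, $\omega,\omega'\in\mathbb S^{d-1}$ and $z\in\re^d$ we set
\begin{equation}\label{eq-Phi}
\Phi=\f_+(x,k\omega)-\f_+(z,k\omega)+\f_-(z,k\omega')-\f_-(y,k\omega')-tk^2/2.
\end{equation}
The two middle terms generate the classical scattering map, up to the error $V_\pm$; see \cite[Section~4]{N}. A critical point of $\Phi$ thus describes a ray which goes from $y$ to $x$ in time $t$ and passes through $z$.

Let $n=x/r$, $n'=-y/\rho$, and let $\Pi,\Pi'$ be the orthogonal projections onto $n^\perp$, $(n')^\perp$. We use the coordinates $p=\Pi\omega$, $p'=\Pi'\omega'$, so that
\[
\omega=p+\sqrt{1-|p|^2}\,n,\qquad\omega'=p'+\sqrt{1-|p'|^2}\,n',
\]
and we consider $\Phi$ on the convex set
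\[
D=\{(k,p,p',z)\mid k_0\leq k\leq k_1,\ |p|\leq\e,\ |p'|\leq\e,\ |z|\leq10\e\rho\}.
\]
By \eqref{eq-small}, the first two terms of \eqref{eq-Phi} add up to $kr\sqrt{1-|p|^2}+O(\e r)$, and the next two to $k\rho\sqrt{1-|p'|^2}+O(\e\rho)$, in the $C^2$ norm with respect to $(k,p)$ and $(k,p')$, respectively. Hence on $D$
\begin{equation}\label{eq-dk}
\pa_k\Phi=r+\rho-tk+O(\e r),
\end{equation}
and
\begin{equation}\label{eq-hess}
\begin{aligned}
\pa_k^2\Phi&=-t+O(\e r),&\pa_p^2\Phi&=-kr+O(\e r),&\pa_{p'}^2\Phi&=-k\rho+O(\e\rho),\\
\pa_k\pa_p\Phi&=O(\e r),&\pa_k\pa_{p'}\Phi&=O(\e\rho),&\pa_p\pa_{p'}\Phi&=0.
\end{aligned}
\end{equation}
We also have
\begin{equation}\label{eq-dz}
\pa_z\Phi=k(\omega'-\omega)+(\pa_xu_-)(z,k\omega')-(\pa_xu_+)(z,k\omega).
\end{equation}
The natural variables for $\Phi$ are
\begin{equation}\label{eq-scaled}
r^{1/2}k,\qquad r^{1/2}p,\qquad\rho^{1/2}p',\qquad\rho^{-1/2}z,
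\end{equation}
and we measure its gradient in these variables by
\[
m_0^2=1+r^{-1}|\pa_k\Phi|^2+r^{-1}|\pa_p\Phi|^2+\rho^{-1}|\pa_{p'}\Phi|^2,\qquad m^2=m_0^2+\rho|\pa_z\Phi|^2.
\]
We set
\begin{equation}\label{eq-R}
R=\max\bigl(\rho^{1/2},(\delta\rho)^{1/(1+\mu)}\bigr),\quad\text{so that}\quad\delta R^{-\mu}\leq R/\rho.
\end{equation}
Let $D^*$ be the subset of $D$ on which $|z|\geq R$, $|\Pi'z|\geq|z|/2$, $(z,k\omega)\in\Gamma^0_+$ and $(z,k\omega')\in\Gamma^0_-$. Let $C_1=4+3/k_0$. The next lemma is the main step towards Theorem~\ref{thm-upper}.

\begin{lem}\label{lem-volume}
Suppose $t\approx r$, and let $M\geq1$.
\begin{itemize}
\item[(i)] For each fixed $z$, the set of $(k,p,p')$ with $(k,p,p',z)\in D$ and $m_0\leq M$ has measure at most $CM^{2d-1}r^{-d/2}\rho^{-(d-1)/2}$.
\item[(ii)] If $|n-n'|\leq C_1\e$, then
\[
\int_{D^*\cap\{m\leq M\}}|z|^{-1}\,dk\,dp\,dp'\,dz\leq CM^{3d-1}r^{-d/2}\rho^{-(d-1)/2}R^{d-1}.
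\]
\end{itemize}
\end{lem}

\begin{proof}
(i) By \eqref{eq-hess}, the Hessian of $\Phi$ in the first three groups of variables in \eqref{eq-scaled} is $-\mathrm{diag}(t/r,k,k)+O(\e)$. It is uniformly negative definite on a convex set. Hence the set in question has diameter at most $CM$ in these $2d-1$ variables.

(ii) Take two points of $D^*\cap\{m\leq M\}$, and denote by $[F]$ the difference of the values of a function $F$ at these points. Let
\[
X=\rho\bigl(|[k]|+|[p]|+|[p']|\bigr)+|[z]|.
\]
By \eqref{eq-dz}, \eqref{eq-small} and $n-n'=O(\e)$, we have on $D$
\[
\pa_z\pa_k\Phi=O(\e),\qquad\pa_z\pa_p\Phi=-k\Pi'+O(\e),\qquad\pa_z\pa_{p'}\Phi=k\Pi'+O(\e).
\]
We integrate these relations and \eqref{eq-hess} along the segment joining the two points. If $\bar k$ is the mean value of $k$ on the segment, then
\begin{align*}
(\rho/r)[\pa_k\Phi]&=-(t/r)\rho[k]+O(\e X),\\
(\rho/r)[\pa_p\Phi]&=-\bar k\bigl(\rho[p]+(\rho/r)\Pi'[z]\bigr)+O(\e X),\\
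[\pa_{p'}\Phi]&=-\bar k\bigl(\rho[p']-\Pi'[z]\bigr)+O(\e X).
\end{align*}
The left hand sides are bounded by $2M\rho^{1/2}\leq2MR$. At each of the two points, \eqref{eq-dz}, \eqref{eq-eik} and \eqref{eq-R} give
\[
|\omega-\omega'|\leq C(M\rho^{-1/2}+\delta R^{-\mu})\leq CMR/\rho.
\]
Moreover $\rho[\omega-\omega']=\rho[p]-\rho[p']+O(\e X)$. Therefore each of
\[
\rho[k],\qquad\rho[p]+(\rho/r)\Pi'[z],\qquad\rho[p']-\Pi'[z],\qquad\rho[p]-\rho[p']
\]
is bounded by $CMR+O(\e X)$. Subtracting the last two from the second, we obtain $(1+\rho/r)\Pi'[z]$. Thus $\Pi'[z]$, $\rho[p]$ and $\rho[p']$ obey the same bound. As $\e$ is small, it follows that $X\leq CMR+2|n'\cdot[z]|$, and hence
\begin{equation}\label{eq-tube}
|\Pi'[z]|\leq CMR+O(\e|n'\cdot[z]|).
\end{equation}

Let $Z$ be the projection of $D^*\cap\{m\leq M\}$ to the $z$-space, which we may assume is not empty. By \eqref{eq-tube}, each slice of $Z$ perpendicular to $n'$ has diameter at most $CMR$. Since $|\Pi'z|\geq|z|/2$ on $Z$, \eqref{eq-tube} also gives $|z|\leq3|\tilde z|+CMR$ for $z,\tilde z\in Z$. So $Z\subset\{\ell\leq|z|\leq CM\ell\}$, where $\ell=\inf_Z|z|\geq R$. Consequently
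\[
\int_Z|z|^{-1}dz\leq\ell^{-1}\cdot CM\ell\cdot(MR)^{d-1}=CM^dR^{d-1}.
\]
Together with (i), this proves (ii).
\end{proof}

\subsection{Conjugate points}\label{sub-conj}

This subsection is needed only for Theorem~\ref{thm-all}, and the notation of Subsection~\ref{sub-volume} is not used in it. We suppose $d\geq3$ and $\mu_*<1$, and we fix $\nu,\nu'$ with $0<\nu<\mu_*<\nu'<2\nu$. Recall that $\pa_x^\alpha V=O(\jap{x}^{-\nu-|\alpha|})$.

\begin{lem}\label{lem-xray}
There are $y\in\re^d$ with $|y|$ arbitrarily large, and unit vectors $\omega,v$ with $y\perp\omega$, $v\perp\omega$, such that
\[
\int_\re(v\cdot\pa_x)^2V(y+\tau\omega)\,d\tau\geq|y|^{-1-\nu'}.
\]
\end{lem}

\begin{proof}
Suppose that the opposite inequality holds whenever $|y|$ is large. Let $P$ be an affine two-dimensional plane at a large distance $\ell$ from the origin, let $y_0\in P$ be the nearest point, and let $f\in L^1(P)$ be the Laplacian of $V|_P$. For an orthonormal pair $v,\omega$ parallel to $P$, set
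\[
F(s)=\int_\re v\cdot\pa_xV(y_0+sv+\tau\omega)\,d\tau.
\]
Then $F(s)\to0$ as $|s|\to\infty$, and
\[
F'(s)=\int_\re f(y_0+sv+\tau\omega)\,d\tau\leq(\ell^2+s^2)^{-(1+\nu')/2}.
\]
Since $\int F'=0$, this one-sided bound implies $\|F'\|_{L^1}\leq C\ell^{-\nu'}$. The Fourier transform of $F'$ is, up to a constant, the restriction of $\hat f$ to $\re v$. As $v$ is arbitrary, $|\hat f|\leq C\ell^{-\nu'}$ everywhere. The symbol estimates also give $|\hat f(\xi)|\leq C_N(\ell|\xi|)^{-N}$ for all $N$. By Fourier inversion, $\sup|f|\leq C\ell^{-2-\nu''}$ for any $\nu''\in(\mu_*,\nu')$.

Thus the trace of $\pa_x^2V(x)$ on a plane through $x$ is $O(|x|^{-2-\nu''})$ if the plane has distance more than $|x|/2$ from the origin. For $d\geq3$ these planes form a nonempty open subset of the Grassmannian. A symmetric matrix is determined by its traces on such a set: if they vanish, they vanish on all planes by analyticity, so any two eigenvalues add up to zero, and the matrix is zero. Hence $\pa_x^2V=O(|x|^{-2-\nu''})$. Integrating twice from infinity we get $V=O(|x|^{-\nu''})$, which contradicts $\nu''>\mu_*$.
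\end{proof}

\begin{lem}\label{lem-conj}
Let $k>0$. For a sequence of $R\to\infty$ there are a solution of $\ddot x=-\pa_xV(x)$ and a time $t\in[cR^{1+\nu},CR^{1+\nu'}]$ with the following properties.
\begin{itemize}
\item[(i)] $|x(s)|\geq c(R+|s|)$ and $|\dot x(s)|=k+O(R^{-\nu})$ for $s\in\re$.
\item[(ii)] Let $Q(s)=\pa_x^2V(x(s))$, and let $A,B$ be the matrix solutions of $\ddot X=-QX$ with $(A,\dot A)=(1,0)$ and $(B,\dot B)=(0,1)$ at $s=-t/2$. Then $B(t/2)$ is singular, and
\[
\|A(s)\|+t^{-1}\|B(s)\|\leq C\beta^2\quad\text{for }|s|\leq t/2,\quad\text{where }\beta=R^{\nu'-\nu}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Take $y,\omega,v$ from Lemma~\ref{lem-xray}, put $R=|y|$, and let $x(0)=y$, $\dot x(0)=k\omega$. As long as $|\dot x-k\omega|\leq k/4$, we have $|x(s)|\geq c(R+|s|)$, and hence $|\dot x-k\omega|\leq CR^{-\nu}$. By continuity these bounds hold for all $s$ when $R$ is large. This proves (i), and shows that
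\[
\int\|Q\|\,ds\leq CR^{-1-\nu},\qquad\int|s|\,\|Q\|\,ds\leq CR^{-\nu}.
\]
Since $|x(s)-y-sk\omega|\leq CR^{-\nu}|s|$ and $\nu'<2\nu$, we also have
\[
q_0:=\int_\re v\cdot Q(s)v\,ds\geq k^{-1}R^{-1-\nu'}-CR^{-1-2\nu}\geq cR^{-1-\nu'}.
\]
Let $T=4/q_0$ and $Y(s)=(1-|s|/T)v$. Then
\[
\int_{-T}^T\bigl(|\dot Y|^2-Y\cdot QY\bigr)ds\leq\frac2T-q_0+\frac{CR^{-\nu}}{T}<0.
\]
The lowest Dirichlet eigenvalue of $-\pa_s^2-Q$ on $[-t/2,t/2]$ is continuous in $t$, positive for small $t$, and negative for $t=2T$. So it vanishes for some $t<2T\leq CR^{1+\nu'}$, and then $B(t/2)$ is singular. The eigenfunction $Y$ satisfies
\[
\int|\dot Y|^2\leq\sup|Y|^2\int\|Q\|\leq CtR^{-1-\nu}\int|\dot Y|^2,
\]
whence $t\geq cR^{1+\nu}$.

For any solution of $\ddot Y=-QY$, we have on $[-t/2,t/2]$
\[
\sup|\dot Y|\leq|\dot Y(0)|+CR^{-1-\nu}|Y(0)|+CR^{-\nu}\sup|\dot Y|.
\]
Hence the map $(Y(0),t\dot Y(0))\mapsto(Y(s),t\dot Y(s))$ has norm at most $C\beta$. It is symplectic, so its inverse has the same norm. Passing from $-t/2$ to $0$ and then to $s$, we obtain the bound in (ii).
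\end{proof}

\section{Modifiers and point sources}\label{sec-mod}

\subsection{Modifiers}

We return to the setting of Subsection~\ref{sub-phase}. With $\tilde\f_\pm=x\cdot\xi+\tilde u_\pm$, we have
\begin{gather*}
(H-|\xi|^2/2)(e^{i\tilde\f_\pm}a)=e^{i\tilde\f_\pm}(-i\xi\cdot\pa_xa+L_\pm a),\\
L_\pm a=-i\pa_x\tilde u_\pm\cdot\pa_xa+\bigl(V_\pm-\tfrac i2\triangle\tilde u_\pm\bigr)a-\tfrac12\triangle a.
\end{gather*}
By \eqref{eq-eik}, $L_\pm$ lowers the order by $1+\mu_0$ on each $\Gamma_\pm(\theta)$. We set $a_{\pm,0}=1$ and
\[
a_{\pm,j+1}(x,\xi)=i\int_0^{\pm\infty}(L_\pm a_{\pm,j})(x+s\xi,\xi)\,ds.
\]
Then $a_{\pm,j}\in S^{-j\mu_0}$, and an asymptotic sum $a_\pm$ of these symbols satisfies $-i\xi\cdot\pa_xa_\pm+L_\pm a_\pm\in S^{-\infty}$ on $\Gamma^0_\pm$.

For $\theta=2\pi/3$ or $\theta=\pi-\e/4$, we define
\[
J^\theta_\pm f(x)=(2\pi)^{-d/2}\int e^{i\f_\pm(x,\xi)}A^\theta_\pm(x,\xi)\hat f(\xi)\,d\xi.
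\]
Here $A^\theta_\pm$ is the product of $a_\pm$, of $\zeta(x/R_0)$, of a radial cut-off in $\xi$ which equals $1$ on $\Omega_1$ and is supported in $\Omega_2$, and of an angular cut-off which equals $1$ on $\Gamma_\pm(\theta)$ and is supported in $\Gamma_\pm(\theta+\e/10)$. The operator $G^\theta_\pm=HJ^\theta_\pm-J^\theta_\pm H_0$ has the same form. Modulo $S^{-\infty}$, its amplitude is a symbol
\begin{equation}\label{eq-g}
g^\theta_\pm\in S^{-1},\qquad\supp g^\theta_\pm\subset\Gamma^0_\pm\cap\{\theta\leq\angle(x,\pm\xi)\leq\theta+\e/10\}.
\end{equation}
These operators are bounded on all polynomially weighted $L^2$ spaces. We write $J_\pm,G_\pm,A_\pm,g_\pm$ for $\theta=2\pi/3$, and $\tilde J_\pm,\tilde G_\pm,\tilde A_\pm,\tilde g_\pm$ for $\theta=\pi-\e/4$.

We quote three results of long-range scattering theory. Let $\cR_\pm(\lambda)=(H-\lambda\mp i0)^{-1}$, and let $\cF$ be the Fourier transform. The inner product is antilinear in the first entry.

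\smallskip
\noindent(a) \emph{Wave operators} (\cite{IK1}, \cite{Y2}). The limits
\[
W_\pm=\slim_{t\to\pm\infty}e^{itH}J^\theta_\pm e^{-itH_0}
\]
exist and do not depend on $\theta$. They intertwine $H_0$ and $H$, and map the spectral subspace $E_{I_1}(H_0)L^2$ unitarily onto $E_{I_1}(H)L^2$. We set $S=W_+^*W_-$.

\smallskip
\noindent(b) \emph{Microlocal resolvent estimates} (\cite{IK0}, \cite{JMP}, \cite{Jen}). Let $P_\pm$ be pseudodifferential operators with symbols in $S^0$, supported in $\Gamma_\pm(2\pi/5)$ and in a compact set of $\xi\neq0$. For any $j,N$ there is $M$ such that
\begin{gather*}
\jap{x}^{-M}\pa_\lambda^j\cR_\pm(\lambda)\jap{x}^{-M},\qquad\jap{x}^NP_\mp^*\pa_\lambda^j\cR_\pm(\lambda)\jap{x}^{-M},\\
\jap{x}^NP_-^*\pa_\lambda^j\cR_+(\lambda)P_+\jap{x}^N
\end{gather*}
are bounded on $L^2$, uniformly for $\lambda\in I_2$.

These bounds are uniform in case (II). Indeed, the proofs in \cite{JMP,Jen} depend on $V$ only through its symbol estimates and the Mourre estimate for the dilation generator $\mathcal A$. In case (II) the latter holds uniformly and without a compact remainder, since
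\[
i[H,\mathcal A]=2H-(2V+x\cdot\pa_xV)\geq2H-\min I_2.
\]

\smallskip
\noindent(c) \emph{Stationary formulas} (\cite{IK2}, \cite{Y2}; see also \cite[Appendix~A]{N}). If $f$ belongs to all weighted $L^2$ spaces, then
\begin{equation}\label{eq-Wstar}
(\cF W_\pm^*f)(\xi)=\cF\bigl[(J_\pm^*-G_\pm^*\cR_\pm(\lambda))f\bigr](\xi)\quad\text{with }\lambda=|\xi|^2/2.
\end{equation}
Next let $\hat f,\hat g$ be smooth and supported in $\Omega_1$, and put
\[
f_\lambda(x)=(2\pi)^{-d/2}k^{d-2}\int_{\mathbb S^{d-1}}e^{ikx\cdot\omega}\hat f(k\omega)\,d\omega,\qquad\lambda=k^2/2.
\]
Then $G_+f_\lambda$ and $G_-g_\lambda$ are Schwartz functions, and
\begin{equation}\label{eq-S}
\jap{f,Sg}=-2\pi i\int\Bigl(\jap{J_+f_\lambda,G_-g_\lambda}-\jap{G_+f_\lambda,\cR_+(\lambda)G_-g_\lambda}\Bigr)d\lambda.
\end{equation}

\smallskip
By \eqref{eq-g}, $g_\pm$ is supported in $\Gamma_\mp(\pi/3)$. Hence, for suitable $P_\pm$ as in (b), $G_\pm-P_\mp G_\pm$ has a kernel in the Schwartz class. So (b) has two consequences. First, the kernel of $\cF G_+^*\cR_+(\lambda)G_-\cF^*$ is smooth in all its variables, including $\lambda$, with bounded derivatives. Second, by \eqref{eq-Wstar}, for each $N$ there is $M$ such that
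\begin{equation}\label{eq-Wsmooth}
\|\cF W_\pm^*f\|_{C^N}\leq C\|\jap{\cdot}^Mf\|_{L^2}.
\end{equation}

We also use two standard facts about $\chi_1(H)$ for $\chi_1\in C_0^\infty(\re)$. It is a pseudodifferential operator with symbol in $S^0$, and modulo a Schwartz function this symbol is supported where $|\xi|^2/2+V(x)\in\supp\chi_1$. In particular, its kernel is $O(\jap{x-y}^{-N})$ for all $N$. Moreover,
\begin{equation}\label{eq-growth}
\|\jap{x}^Ne^{isH}\chi_1(H)\jap{x}^{-N}\|\leq C_N\jap{s}^N.
\end{equation}

\subsection{Point sources}

We begin with the integrals which involve only one of the two phases. They decay at the free rate, as in \cite{BT1}.

\begin{lem}\label{lem-free}
Let $b$ range over a bounded set of smooth functions supported in $\Omega_1$, and let $t\geq0$. Then
\[
\int e^{i(\f_\pm(x,\xi)-\f_\pm(y,\xi)-t|\xi|^2/2)}b(\xi)\,d\xi=O(\jap{t}^{-d/2}).
\]
Unless $|x-y|\approx t$, the integral is $O((1+t+|x-y|)^{-N})$ for all $N$.
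\end{lem}

\begin{proof}
Every $\xi$-derivative of $u_\pm(x,\xi)-u_\pm(y,\xi)$ is $O(|x-y|)$, and those of first and second order are bounded by $\e|x-y|$. Unless $|x-y|\approx t$, the gradient of the phase is therefore at least $c(t+|x-y|)$ on $\Omega_1$, and Lemma~\ref{lem-ibp} applies. If $|x-y|\approx t$ and $t\geq1$, the Hessian is $-t+O(\e t)$ on all of $\re^d$, and we use Lemma~\ref{lem-ibp} in the variable $t^{1/2}\xi$.
\end{proof}

By an \emph{amplitude} we now mean a family $b(x,\cdot)$, $x\in\re^d$, of functions supported in $\Omega_1$ and bounded in $C^\infty$. It is \emph{negligible} if $\jap{x}^Nb$ is an amplitude for all $N$. For a given sign $\pm$, we call $b$ \emph{narrow} if it is supported in $\Gamma_\pm(\e)\cap\{|x|\geq1\}$. We call it \emph{wide} if it is supported in $\Gamma_\pm(\pi-\e/3)$ up to a negligible amplitude. Narrow amplitudes are thus wide. We define $v_x^\pm[b]$ by
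\[
\cF v_x^\pm[b](\xi)=(2\pi)^{-d/2}e^{-i\f_\pm(x,\xi)}b(x,\xi).
\]

\begin{lem}\label{lem-out}
If $b$ is wide and $\chi_1\in C_0^\infty(\re)$, then for all $N$ and $\pm t\geq0$,
\[
\bigl\|\jap{\cdot}^N\chi_1(H)(W_\pm-\tilde J_\pm)e^{-itH_0}v_x^\pm[b]\bigr\|_{L^2}\leq C_N(1+|x|+|t|)^{-N}.
\]
\end{lem}

\begin{proof}
We take the upper sign. For $s\geq0$, the value of $\tilde G_+e^{-isH_0}v_x^+[b]$ at $z$ is an integral in $\xi$ with the phase $\f_+(z,\xi)-\f_+(x,\xi)-s|\xi|^2/2$. The gradient of the phase is
\[
z-x-s\xi+O(\jap{z}^{1-\mu/2}+\jap{x}^{1-\mu/2}).
\]
On the support of $\tilde g_+$ and of the main part of $b$, we have $\angle(z,\xi)\geq\pi-\e/4$ and $\angle(x+s\xi,\xi)\leq\pi-\e/3$. Hence $|z-x-s\xi|\geq c(|z|+|x|+s)$, and by Lemma~\ref{lem-ibp} this contribution is $O((1+|z|+|x|+s)^{-N})$.

In the other terms the amplitude decays rapidly in $z$, in $x$, or in both. We then move $e^{i\f_+(z,\xi)}$, $e^{-i\f_+(x,\xi)}$, or both, into the amplitude. This amounts to setting $z=0$ or $x=0$ in the phase, and the same bound follows. The assertion is now a consequence of \eqref{eq-growth} and Cook's formula
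\[
(W_+-\tilde J_+)e^{-itH_0}f=i\int_t^\infty e^{i(s-t)H}\tilde G_+e^{-isH_0}f\,ds.\qedhere
\]
\end{proof}

We write $\chi(H)(\cdot,x)$ for the kernel of $\chi(H)$ as a function of its first variable.

\begin{lem}\label{lem-source}
Let $\chi\in C_0^\infty(\re)$ be supported in $I_0$. There are wide amplitudes $b_\pm$ such that
\[
\chi(H)(\cdot,x)=W_+v_x^+[b_+]+W_-v_x^-[b_-],\qquad x\in\re^d.
\]
Either one of $b_+$, $b_-$ may be required to be narrow.
\end{lem}

\begin{proof}
We make $b_-$ narrow; the other case is symmetric. The first step is the usual factorization through modifiers (see \cite{Rob}, \cite{BT1}). Modulo a Schwartz function, we split the symbol of $\chi(H)$ into $c_++c_-$, with $c_+$ supported in $\Gamma_+(\pi-\e/2)$ and $c_-$ in $\Gamma_-(3\e/4)$. For $b\in S^0$ supported in $\re^d\times\Omega_1$, consider the kernel
\[
(\tilde J_\pm v_x^\pm[b])(z)=(2\pi)^{-d}\int e^{i(\f_\pm(z,\xi)-\f_\pm(x,\xi))}\tilde A_\pm(z,\xi)b(x,\xi)\,d\xi.
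\]
The map $\xi\mapsto\int_0^1\pa_x\f_\pm(x+s(z-x),\xi)\,ds$ is a diffeomorphism by \eqref{eq-small}. This change of variables shows that the kernel defines a pseudodifferential operator. Its principal symbol at $(x,\pa_x\f_\pm(x,\xi))$ is $\tilde A_\pm b\,|\det\pa_x\pa_\xi\f_\pm|^{-1}$, and all terms of its expansion are supported in the image of $\supp b$.

As $|x|\to\infty$ we have $\pa_x\f_\pm-\xi\to0$, and $\tilde A_\pm\to1$ on $\Gamma_\pm(\pi-\e/4)\cap\{\xi\in\Omega_1\}$. We can therefore solve for $b$ order by order so that the symbol is $c_\pm$. This gives a wide $b_+$ and a narrow $b_-$ such that
\[
\chi(H)(z,x)-\sum_\pm(\tilde J_\pm v_x^\pm[b_\pm])(z)
\]
is a Schwartz function of $(z,x)$.

Let $w_x=\chi(H)(\cdot,x)-\sum_\pm W_\pm v_x^\pm[b_\pm]$. It belongs to $E_{I_1}(H)L^2$, so $w_x=\chi_1(H)w_x$ if $\chi_1=1$ on $I_1$. By the first step and Lemma~\ref{lem-out}, $\|\jap{\cdot}^Nw_x\|\leq C_N\jap{x}^{-N}$ for all $N$. By \eqref{eq-Wsmooth}, $W_+^*w_x=v_x^+[b']$ with a negligible $b'$. Since $w_x=W_+W_+^*w_x$, it remains to add $b'$ to $b_+$.
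\end{proof}

\section{The scattering operator and the upper bound}\label{sec-upper}

We now estimate the scattering operator between two point sources. We use the notation of Subsection~\ref{sub-volume}.

\begin{lem}\label{lem-S}
Let $b_\pm$ be narrow, $t\geq0$ and $r=|x|\geq\rho=|y|\geq1$. Then
\[
\Sigma=\bigl\langle v_x^+[b_+],\,Se^{-itH_0}v_y^-[b_-]\bigr\rangle
\]
satisfies $|\Sigma|\leq C\jap{t}^{-d/2}(R^2/\rho)^{(d-1)/2}$ if $t\approx r$, and $|\Sigma|\leq C_N\jap{t}^{-N}$ for all $N$ otherwise.
\end{lem}

\begin{proof}
By \eqref{eq-S} and $\f_\pm(0,\xi)=0$,
\begin{equation}\label{eq-Sigma}
\Sigma=\int e^{i\Phi}\,b\,c_1\,d\omega'\,dz\,d\omega\,dk+\int e^{i\Phi|_{z=0}}\,b\,c_2\,d\omega'\,d\omega\,dk.
\end{equation}
Here the integration in $\omega'$ is performed first, and
\[
b=\overline{b_+(x,k\omega)}\,b_-(y,k\omega'),\qquad c_1=\mathrm{const}\cdot k^{2d-3}\,\overline{A_+(z,k\omega)}\,g_-(z,k\omega').
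\]
The function $c_2(k,\omega,\omega')$ collects the resolvent term and the $S^{-\infty}$ part of the amplitude of $G_-$. It is smooth, with bounded derivatives. The function $c_1$ is a symbol of order $-1$ in $z$. On its support $|z|\geq R_0$, and by \eqref{eq-g} the component of $z$ orthogonal to $\omega'$ has length at least $3|z|/4$.

\emph{Step 1: large $z$.} We first insert the factor $\zeta(z/(5\e\rho))$ in the first integral. Then $|z|\geq5\e\rho$. By \eqref{eq-small} and $|p'|\leq\e$, the gradient of $\f_-(z,k\omega')-\f_-(y,k\omega')$ with respect to $\omega'\in\mathbb S^{d-1}$ has length at least
\[
k\bigl((3/4-\e)|z|-2\e\rho\bigr)\geq k|z|/4.
\]
All derivatives of this function in $(k,\omega')$ are $O(|z|)$. Hence its exponential, integrated in $\omega'$ against the amplitude, is $O(|z|^{-N})$ for all $N$, together with its derivatives in $(k,\omega)$. After the integration in $z$, this part of $\Sigma$ takes the form
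\[
\int e^{i(\f_+(x,\xi)-t|\xi|^2/2)}\,\tilde b(\xi)\,d\xi,\qquad\xi=k\omega,
\]
with $\tilde b$ supported in $\Omega_1$ and bounded in $C^\infty$, uniformly in $x,y$. Lemma~\ref{lem-free}, with the second point at the origin, gives the required bounds because $R^2\geq\rho$.

From now on we replace $c_1$ by $(1-\zeta(z/(5\e\rho)))c_1$. It is still a symbol of order $-1$, uniformly in $\rho$, and $bc_1$ is supported in $D$. Unless $t\approx r$, \eqref{eq-dk} gives $|\pa_k\Phi|\geq c(t+r)$, while all derivatives of $\Phi$ in $k$ are $O(t+r)$. Both integrals in \eqref{eq-Sigma} are then $O((t+r)^{-N})$. So we may suppose $t\approx r$.

\emph{Step 2: fixed $z$.} The terms of $\Phi$ containing $\f_+$ or $t$ depend on $(k,p)$ but not on $p'$, and their derivatives in these variables are $O(r)$. The terms containing $\f_-$ do not depend on $p$, and their derivatives in $(k,p')$ are $O(\rho)$. Hence all derivatives of $\Phi$ of order at least two in the first three groups of variables in \eqref{eq-scaled} are bounded. We apply Lemma~\ref{lem-ibp}, split the domain into the sets $\{M/2<m_0\leq M\}$ with $M=1,2,4,\dots$, and use Lemma~\ref{lem-volume}(i). This gives
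\begin{equation}\label{eq-fixedz}
\Bigl|\int e^{i\Phi}\,b\,c_1\,d\omega'\,d\omega\,dk\Bigr|\leq C|z|^{-1}r^{-d/2}\rho^{-(d-1)/2}.
\end{equation}
In the same way, the second integral in \eqref{eq-Sigma} is $O(r^{-d/2}\rho^{-(d-1)/2})$.

If $|n-n'|>C_1\e$, then $|\pa_z\Phi|\geq\e$ on $D$ by \eqref{eq-dz}, and each integration by parts in $z$ gains a factor $|z|^{-1}$. Thus
\[
\int e^{i(\f_-(z,k\omega')-\f_+(z,k\omega))}c_1\,dz
\]
has bounded derivatives in $(k,p,p')$, and it can be treated like $c_2$.

\emph{Step 3: the forward direction.} Let $|n-n'|\leq C_1\e$. We split the first integral by means of $\zeta(z/R)$. By \eqref{eq-fixedz} and $d\geq2$, the part with $|z|\leq2R$ is bounded by
\begin{equation}\label{eq-goal}
Cr^{-d/2}\rho^{-(d-1)/2}R^{d-1}.
\end{equation}
The other part is supported in $D^*$, and there we use Lemma~\ref{lem-ibp} in all the variables \eqref{eq-scaled}. Let us check that the derivatives of $\Phi$ of order at least two are bounded in these variables. Those without a derivative in $z$ were considered in Step~2. Those with exactly one derivative in $z$ are $O(\rho^{1/2}\rho^{-1/2})$ by \eqref{eq-dz}. Those with $j\geq2$ derivatives in $z$ are, by \eqref{eq-eik} and \eqref{eq-R}, bounded by
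\[
C\delta|z|^{1-\mu-j}\rho^{j/2}\leq C\delta\rho R^{-1-\mu}(\rho^{1/2}/R)^{j-2}\leq C.
\]
As $|z|\geq\rho^{1/2}$, all derivatives of the amplitude in the variables \eqref{eq-scaled} are $O(|z|^{-1})$. This part is therefore bounded by
\[
C_N\int_{D^*}m^{-N}|z|^{-1}\,dk\,dp\,dp'\,dz.
\]
We take $N=3d$ and sum the bounds of Lemma~\ref{lem-volume}(ii) over $M=1,2,4,\dots$. The result is again \eqref{eq-goal}, which is the assertion since $r\approx t$.
\end{proof}

\begin{lem}\label{lem-compact}
Let $\chi\in C_0^\infty(\re;\re)$ be supported in $I_0$. For $t\geq0$ and $|x|\geq|y|$, the kernel of $e^{-itH}\chi(H)$ satisfies
\begin{equation}\label{eq-compact}
|K(t,x,y)|\leq C\jap{t}^{-d/2}\bigl(1+\delta^2\min(t,|y|)^{1-\mu}\bigr)^{\frac{d-1}{2(1+\mu)}}.
\end{equation}
If neither $|x-y|$ nor $|x|$ lies in $[t/(2C_0),2C_0t]$, then $|K(t,x,y)|\leq C_N\jap{t}^{-N}$ for all $N$.
\end{lem}

\begin{proof}
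Enlarging $I_0$ slightly, we choose a real $\chi_0\in C_0^\infty(\re)$ supported in $I_0$ with $\chi_0\chi=\chi$. By Lemma~\ref{lem-source},
\[
\chi(H)(\cdot,y)=\sum_\pm W_\pm v_y^\pm[b_\pm],\qquad\chi_0(H)(\cdot,x)=\sum_\pm W_\pm v_x^\pm[b'_\pm],
\]
where we take $b_-$ and $b'_+$ narrow. Then
\begin{align*}
K(t,x,y)&=\bigl(\chi_0(H)W_+e^{-itH_0}v_y^+[b_+]\bigr)(x)+\bigl\langle v_x^-[b'_-],e^{-itH_0}v_y^-[b_-]\bigr\rangle\\
&\quad+\bigl\langle v_x^+[b'_+],Se^{-itH_0}v_y^-[b_-]\bigr\rangle.
\end{align*}
In the first term we may replace $W_+$ by $\tilde J_+$ with an error $O(\jap{t}^{-N})$. This follows from Lemma~\ref{lem-out}, since $\chi_1(H)$ maps $L^2$ into $L^\infty$ for $\chi_1\in C_0^\infty(\re)$. Both assertions for this term then follow from Lemma~\ref{lem-free} and the rapid off-diagonal decay of the kernel of $\chi_0(H)$. The second term is covered directly by Lemma~\ref{lem-free}.

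The third term vanishes if $|y|<1$. Otherwise we apply Lemma~\ref{lem-S}, and note that
\[
R^2/\rho=\max(1,\delta^2\rho^{1-\mu})^{1/(1+\mu)}
\]
and that $\rho\leq C_0t$ when $t\approx r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-upper}]
Since $H$ commutes with complex conjugation, we may suppose $t>0$ and $|x|\geq|y|$. For compactly supported $\chi$, the theorem is \eqref{eq-compact} in case (I).

Choose a real $\chi_*\in C_0^\infty((0,\infty))$ with $\sum_{j\in\mathbb Z}\chi_*(4^{-j}\lambda)=1$ for $\lambda>0$, and choose the intervals $I_0,I_1,I_2$ according to $\chi_*$. It remains to treat $\chi(\lambda)=\sum_{j\geq j_0}\chi_*(4^{-j}\lambda)$ with a large $j_0$. Put $\kappa=2^j$. The kernel of $e^{-itH}\chi_*(\kappa^{-2}H)$ is
\begin{equation}\label{eq-dyadic}
\kappa^dK_\kappa(\kappa^2t,\kappa x,\kappa y),
\end{equation}
where $K_\kappa$ is the kernel associated with $\chi_*$ and the potential $\kappa^{-2}V(x/\kappa)$. Since $\kappa\jap{x/\kappa}\geq\jap{x}$, this potential satisfies \eqref{eq-delta} with $\delta=\kappa^{\mu-2}$. So we are in case (II) if $j_0$ is large. We have
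\[
\delta^2\min(\kappa^2t,\kappa|y|)^{1-\mu}\leq\min(t,|y|)^{1-\mu},
\]
and by Lemma~\ref{lem-compact} each term \eqref{eq-dyadic} is bounded by $Ct^{-d/2}(1+\min(t,|y|))^\sigma$.

For given $(t,x,y)$, the number of $j$ for which $|x-y|$ or $|x|$ lies in $[\kappa t/(2C_0),2C_0\kappa t]$ is bounded by a constant. The other terms are $O(\kappa^d\jap{\kappa^2t}^{-d})$, and their sum is $O(t^{-d/2})$. The series of operators converges strongly on $L^2$, so by dominated convergence its kernel is the sum of the kernels \eqref{eq-dyadic}. This proves the theorem.
\end{proof}

\section{Focusing and the lower bounds}\label{sec-lower}

\subsection{A sequence of lenses}

We prove Theorem~\ref{thm-lens}. By scaling we may take $E=1/2$. If $\chi(E)\neq0$, there is $\chi_1\in C_0^\infty(\re)$ with $\chi\chi_1=1$ near $E$, and $\chi_1(H)$ is bounded on $L^1$. So it suffices to consider $\chi$ equal to $1$ near $E$.

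For a large $R$ we set
\[
\eta=R^{-\mu},\qquad h=R^{\mu-1},\qquad L=R^{1+\mu},
\]
and we fix an integer $N$, independent of $R$, with $\eta^N\leq h^2$. We write $z=(z_1,z')\in\re\times\re^{d-1}$, and $e_1,e_2$ for the first two coordinate vectors. A lens of size $R$ is a potential
\[
V_R(x)=\eta\,Y(x/R),\qquad Y(z)=\vartheta(z_1)\sum_{j=0}^N\eta^jw_j(z').
\]
Here $\vartheta\in C_0^\infty((-1,1))$ is real with $\int\vartheta=1$. The real functions $w_j\in C_0^\infty(\{|z'|<2\})$ do not depend on $R$ and will be chosen below. Our potential is
\begin{equation}\label{eq-V}
V(x)=\sum_{l\geq1}V_{R_l}(x-4R_le_2),\qquad R_l=4^l.
\end{equation}
The $l$-th term is supported in the slab $\{2R_l\leq x_2\leq6R_l\}$, at a distance comparable to $R_l$ from the origin. These slabs are disjoint, so $V$ satisfies Assumption~\ref{ass-V}. We fix $R=R_l$ and move the origin to $4Re_2$. Then $V=V_R$ in the tube $\{|x'|\leq2R\}$.

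We pass to a moving frame by the unitary operators
\[
U_sF(x)=R^{-d/2}e^{i(x_1-Rs/2)}F(x/R-se_1).
\]
For $F=F(s,z)$ and $t=Rs$, a computation using $\eta h=1/R$ gives
\begin{equation}\label{eq-frame}
(i\pa_t-H_0-V_R)U_sF=\eta\,U_s\Bigl(ih\pa_s+\frac{\eta h^2}{2}\triangle-Y(z+se_1)\Bigr)F.
\end{equation}
We fix a real $a_0\in C_0^\infty(\{|z|<1\})$ with $a_0(0)\neq0$, and set
\[
\psi_\pm=U_{\pm3}\bigl(e^{\mp i|z|^2/(2h)}a_0\bigr).
\]
Thus $\psi_-$ is a diverging wave in front of the lens, and $\psi_+$ is a converging wave behind it.

\begin{lem}\label{lem-lens}
The functions $w_j$ can be chosen so that $|\jap{\psi_+,e^{-6iRH}\psi_-}|\geq ch^{1/2}$ for all large $R=R_l$.
\end{lem}

\begin{proof}
We take $F=e^{i\phi/h}a$ with $\phi=\sum_{j=0}^N\eta^j\phi_j$ and $a=\sum_{j=0}^N\eta^ja_j$, where
\begin{align*}
\pa_s\phi_j&=-\vartheta(z_1+s)w_j(z')-\frac12\sum_{j'+j''=j-1}\pa_z\phi_{j'}\cdot\pa_z\phi_{j''},\\
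\pa_sa_j&=\frac{ih}2\triangle a_{j-1}-\sum_{j'+j''=j-1}\Bigl(\pa_z\phi_{j'}\cdot\pa_za_{j''}+\frac12a_{j''}\triangle\phi_{j'}\Bigr)\qquad(j\geq1).
\end{align*}
At $s=-3$ we impose $\phi_0=|z|^2/2$ and $\phi_j=a_j=0$ for $j\geq1$. The $a_j$ are supported in $\supp a_0$ and bounded in $C^\infty$ for $|s|\leq3$. So $U_sF$ is supported in the tube, and the right hand side of \eqref{eq-frame} is $O(\eta^{N+2})$ in $L^2$. Since $R\eta^{N+2}=\eta^{N+1}/h\leq h$, Duhamel's formula gives
\begin{equation}\label{eq-overlap}
\jap{\psi_+,e^{-6iRH}\psi_-}=\int e^{i\Psi(z)/h}a_0(z)a(3,z)\,dz+O(h),
\end{equation}
where $\Psi(z)=\phi(3,z)+|z|^2/2$.

For $|z_1|\leq2$ we have $\int_{-3}^3\vartheta(z_1+s)\,ds=1$, and hence
\[
\Psi(z)=|z'|^2-\sum_{j=0}^N\eta^jw_j(z')+\Bigl(z_1^2+\sum_{j=1}^N\eta^j\Psi_j(z)\Bigr),
\]
where $\Psi_j$ is smooth and depends only on $w_0,\dots,w_{j-1}$. For small $\eta$, the expression in parentheses has a unique critical point in $z_1\in[-2,2]$, which is non-degenerate and $O(\eta)$. The critical value is smooth in $(z',\eta)$, and we expand it as
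\[
\sum_{j=1}^N\eta^j\gamma_j(z')+O(\eta^{N+1}).
\]
The coefficient $\gamma_j$ is determined by $\Psi_1,\dots,\Psi_j$, and so by $w_0,\dots,w_{j-1}$. We can therefore choose the $w_j$ successively so that $w_0=|z'|^2$ and $w_j=\gamma_j$ for $|z'|\leq1$.

With this choice, the critical value of $z_1\mapsto\Psi(z)$ is $O(\eta^{N+1})=o(h)$ for all $|z'|\leq1$. By the stationary phase method in $z_1$, the integral in \eqref{eq-overlap} equals
\[
(\pi h)^{1/2}e^{i\pi/4}\Bigl(\int a_0(0,z')^2\,dz'+o(1)\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lens}]
Let $f_\pm=e^{\mp iLH_0}\psi_\pm$. Since $L/R^2=h$, for $0<\tau\leq1$ we have $e^{-i\tau LH_0}\psi_+=U_{3+\tau L/R}F_\tau$, where
\[
F_\tau(z)=(2\pi i\tau h)^{-d/2}\int e^{i(|z-v|^2-\tau|v|^2)/(2\tau h)}a_0(v)\,dv.
\]
If $|z|\geq2$, then $|(1-\tau)v-z|\geq|z|/2$ on $\supp a_0$. Integration by parts shows that $F_\tau$ is $O(h^M)$ in $L^2(\{|z|\geq2\})$ for every $M$, uniformly in $\tau$. For $s\geq3$, the potential vanishes at the points $x=R(z+se_1)$ with $|z|\leq2$. As $V$ is bounded and $L$ is a fixed power of $1/h$, Duhamel's formula gives $\|e^{iLH}f_+-\psi_+\|=O(h)$.

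Moreover, $|F_1(z)|=h^{-d/2}|\hat a_0(z/h)|$, so that $\|f_+\|_{L^1}=C(Rh)^{d/2}=C\eta^{-d/2}$. In the same way, $\|e^{-iLH}f_--\psi_-\|=O(h)$ and $\|f_-\|_{L^1}=C\eta^{-d/2}$.

Next, $V$ vanishes near $\supp\psi_-$, and
\[
(H_0-\tfrac12)U_s=U_s\bigl(-iR^{-1}\pa_{z_1}-\tfrac12R^{-2}\triangle\bigr).
\]
Each factor $R^{-1}\pa_z$ applied to $e^{i|z|^2/(2h)}a_0$ contributes $O(1/(Rh))=O(\eta)$. Hence
\[
\|(1-\chi(H))\psi_-\|\leq C\|(H-\tfrac12)^N\psi_-\|\leq C\eta^N\leq Ch.
\]
With $t=2L+6R$, these estimates and Lemma~\ref{lem-lens} give
\[
|\jap{f_+,e^{-itH}\chi(H)f_-}|=|\jap{\psi_+,e^{-6iRH}\psi_-}|+O(h)\geq c'h^{1/2}.
\]
Since $\eta^2=1/(Lh)$ and $1/h=L^{(1-\mu)/(1+\mu)}$, we conclude that
\[
\|e^{-itH}\chi(H)\|_{1\to\infty}\geq c\,h^{1/2}\eta^d=c\,L^{-d/2}h^{-(d-1)/2}=c\,L^{-d/2+\sigma}.
\]
Letting $R=R_l\to\infty$ proves the theorem.
\end{proof}

\subsection{Wave packets at a conjugate point}

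\begin{proof}[Proof of Theorem~\ref{thm-all}]
Choose $k>0$ with $\chi(k^2/2)\neq0$, and take $\nu<\mu_*<\nu'$ close to $\mu_*$. Let $R,t,\beta,x(s),Q,A,B$ be as in Lemma~\ref{lem-conj}. Let $\pi_0$ be the orthogonal projection onto a line in the kernel of $B(t/2)$. With a small constant $c_0>0$, we set
\[
w=c_0R^{(2+\nu)/3},\qquad\gamma=w\beta^{-2}t^{-1/2},\qquad X_0=t^{1/2}(1-\pi_0+\gamma^{-1}\pi_0).
\]
Then $\gamma\geq cR^{(1-\nu)/6}\beta^{-5/2}$, which tends to infinity if $\nu'-\nu$ is small. The matrix $X(s)=A(s)X_0+iB(s)X_0^{-1}$ solves $\ddot X=-QX$. By Lemma~\ref{lem-conj}, $\|X(s)\|\leq Cw$ for $|s|\leq t/2$. Since $B(t/2)\pi_0=0$, we also have
\begin{equation}\label{eq-det}
|\det X(-t/2)|=t^{d/2}/\gamma,\qquad|\det X(t/2)|\leq C\beta^{2d}t^{d/2}/\gamma.
\end{equation}

We recall the following facts from \cite{Hag}. The matrix $X(s)$ is invertible. If $\Lambda(s)$ is a primitive of $\frac12|\dot x(s)|^2-V(x(s))$, then the function $\psi_s$ defined by
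\[
\psi_s(x(s)+z)=\pi^{-d/4}(\det X(s))^{-1/2}\exp i\Bigl(\Lambda(s)+\dot x(s)\cdot z+\tfrac12z\cdot\dot X(s)X(s)^{-1}z\Bigr)
\]
solves the Schr\"odinger equation in which $V$ is replaced by its second order Taylor polynomial at $x(s)$. Moreover, $|\psi_s|^2$ is the Gaussian probability density with mean $x(s)$ and covariance $\frac12X(s)X(s)^*$. In particular,
\begin{equation}\label{eq-Lq}
\|\psi_s\|_{L^{q'}}=C_q|\det X(s)|^{1/2-1/q}.
\end{equation}

The Taylor remainder at $x(s)+z$ is bounded by $C|x(s)|^{-3-\nu}|z|^3$ if $|z|\leq|x(s)|/2$. Otherwise it is bounded by $C_M(|z|/|x(s)|)^M$ for any $M\geq2$. By Duhamel's formula and Lemma~\ref{lem-conj}(i),
\begin{align*}
\|e^{-itH}\psi_{-t/2}-\psi_{t/2}\|&\leq\int_\re\Bigl(\frac{Cw^3}{(R+|s|)^{3+\nu}}+\frac{C_Mw^M}{(R+|s|)^M}\Bigr)ds\\
&\leq Cc_0^3+C_MR^{1-M(1-\nu)/3}.
\end{align*}
This is less than $1/4$ if $c_0$ is small and $M,R$ are large.

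The packet $\psi_{-t/2}$ has width $O(\gamma t^{-1/2})=o(1)$ in momentum and width $o(R)$ in position. Hence $\|(H-k^2/2)\psi_{-t/2}\|\to0$. Since $\chi$ is Lipschitz continuous, $\|(\chi(H)-\chi(k^2/2))\psi_{-t/2}\|\to0$, and so
\[
|\jap{\psi_{t/2},e^{-itH}\chi(H)\psi_{-t/2}}|\geq\tfrac12|\chi(k^2/2)|
\]
for large $R$. By \eqref{eq-det} and \eqref{eq-Lq},
\[
\|e^{-itH}\chi(H)\|_{q'\to q}\geq c\bigl(t^{-d/2}\gamma\beta^{-d}\bigr)^{1-2/q}.
\]
Finally, $\gamma\beta^{-d}\geq cR^{(1-\nu)/6-(d+5/2)(\nu'-\nu)}$ and $R\geq ct^{1/(1+\nu')}$. If $\nu$ and $\nu'$ are close enough to $\mu_*$, then $t^{-\sigma_0}\gamma\beta^{-d}\to\infty$ along our sequence, and the theorem follows.
\end{proof}

\appendix

\section{Integration by parts}\label{app}

The following estimate is a standard tool for oscillatory integrals; compare Asada--Fujiwara \cite{AF}. It requires no information about the critical points of the phase.

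\begin{lem}\label{lem-ibp}
Let $a\in C_0^\infty(\re^n)$, and let $\Phi$ be real and smooth near $\supp a$. Suppose $|\pa^\alpha\Phi|\leq C_\alpha\jap{\nabla\Phi}$ on $\supp a$ for $|\alpha|\geq2$. Then for every $N$,
\[
\Bigl|\int e^{i\Phi}a\Bigr|\leq C_N'\int\jap{\nabla\Phi}^{-N}\sum_{|\alpha|\leq N}|\pa^\alpha a|,
\]
where $C_N'$ depends only on $n$, $N$ and the $C_\alpha$.
\end{lem}

\begin{proof}
The operator $\mathcal L=\jap{\nabla\Phi}^{-2}(1-i\nabla\Phi\cdot\nabla)$ satisfies $\mathcal Le^{i\Phi}=e^{i\Phi}$. By the hypothesis, its coefficients and all their derivatives are $O(\jap{\nabla\Phi}^{-1})$ on $\supp a$. We integrate by parts $N$ times.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} K. Asada, D. Fujiwara: On some oscillatory integral transformations in $L^2(\re^n)$. Japan. J. Math. \textbf{4} (1978), 299--361.

\bibitem{BG} M. Beceanu, M. Goldberg: Schr\"odinger dispersive estimates for a scaling-critical class of potentials. Comm. Math. Phys. \textbf{314} (2012), 471--481.

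\bibitem{BTVZ} A. Black, E. Toprak, B. Vergara, J. Zou: Pointwise decay for radial solutions of the Schr\"odinger equation with a repulsive Coulomb potential. arXiv:2309.01313.

\bibitem{BT1} J.-M. Bouclet, N. Tzvetkov: Strichartz estimates for long range perturbations. Amer. J. Math. \textbf{129} (2007), 1565--1609.

\bibitem{BT2} J.-M. Bouclet, N. Tzvetkov: On global Strichartz estimates for non-trapping metrics. J. Funct. Anal. \textbf{254} (2008), 1661--1682.

\bibitem{GJZ} X. Gao, Q. Jia, J. Zhang: Sharp dispersive estimates for the Schr\"odinger equation with an attractive Coulomb potential. arXiv:2609.13639.

\bibitem{GVV} M. Goldberg, L. Vega, N. Visciglia: Counterexamples of Strichartz inequalities for Schr\"odinger equations with repulsive potentials. Int. Math. Res. Not. (2006), Art. ID 13927.

\bibitem{Hag} G. A. Hagedorn: Semiclassical quantum mechanics I. The $\hbar\to0$ limit for coherent states. Comm. Math. Phys. \textbf{71} (1980), 77--93.

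\bibitem{HT1} A. Hoshiya, K. Taira: Dispersive estimates for Schr\"odinger operators with negative Coulomb-like potentials in one dimension. arXiv:2603.29731.

\bibitem{HT2} A. Hoshiya, K. Taira: Modified wave operators are unbounded on $L^p$ for $p\neq2$. arXiv:2609.29729.

\bibitem{IK0} H. Isozaki, H. Kitada: A remark on the micro-local resolvent estimates for two body Schr\"odinger operators. Publ. Res. Inst. Math. Sci. \textbf{21} (1985), 889--910.

\bibitem{IK1} H. Isozaki, H. Kitada: Modified wave operators with time-independent modifiers. J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{32} (1985), 77--104.

\bibitem{IK2} H. Isozaki, H. Kitada: Scattering matrices for two-body Schr\"odinger operators. Sci. Papers College Arts Sci. Univ. Tokyo \textbf{35} (1985), 81--107.

\bibitem{Jen} A. Jensen: Propagation estimates for Schr\"odinger-type operators. Trans. Amer. Math. Soc. \textbf{291} (1985), 129--144.

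\bibitem{JMP} A. Jensen, E. Mourre, P. Perry: Multiple commutator estimates and resolvent smoothness in quantum scattering theory. Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{41} (1984), 207--225.

\bibitem{JZ} Q. Jia, J. Zhang: The effect of geometric focusing on dispersive estimates for the Schr\"odinger and wave equations. arXiv:2606.09280.

\bibitem{JSS} J.-L. Journ\'e, A. Soffer, C. D. Sogge: Decay estimates for Schr\"odinger operators. Comm. Pure Appl. Math. \textbf{44} (1991), 573--604.

\bibitem{Miz} H. Mizutani: Strichartz estimates for Schr\"odinger equations with slowly decaying potentials. J. Funct. Anal. \textbf{279} (2020), 108789.

\bibitem{N} S. Nakamura: Long-range scattering matrix for Schr\"odinger-type operators. Anal. PDE \textbf{15} (2022), 1725--1762; arXiv:1804.05488.

\bibitem{Rob} D. Robert: Relative time-delay for perturbations of elliptic operators and semiclassical asymptotics. J. Funct. Anal. \textbf{126} (1994), 36--82.

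\bibitem{Sch} W. Schlag: Dispersive estimates for Schr\"odinger operators: a survey. In: Mathematical Aspects of Nonlinear Dispersive Equations, Ann. of Math. Stud. \textbf{163}, Princeton Univ. Press, 2007, 255--285.

\bibitem{Y1} D. Yafaev: The scattering amplitude for the Schr\"odinger equation with a long-range potential. Comm. Math. Phys. \textbf{191} (1998), 183--218.

\bibitem{Y2} D. Yafaev: High-energy and smoothness asymptotic expansion of the scattering amplitude. J. Funct. Anal. \textbf{202} (2003), 526--570.

\bibitem{Yaj} K. Yajima: The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators. J. Math. Soc. Japan \textbf{47} (1995), 551--581.

\end{thebibliography}

\end{document}
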